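# Polynomial Integrals of Mechanical Systems with a Nonconstant Potential on a Riemannian Two-Torus

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In [1, Conjecture 3.3] Bolsinov, Matveev, Miranda, and Tabachnikov stated the following conjecture on natural Hamiltonian systems on the two-torus with an arbitrary metric and a nonconstant potential. If such a system has an integral of odd degree in the momenta, then it has a linear integral. If it has a nontrivial integral of even degree, then it has a nontrivial quadratic one. They pointed out that the question is open already for degrees 3 and 4. We prove the conjecture in all degrees, without assuming analyticity.

By uniformization, the torus $\mathbb T$ is the quotient of the plane of $z=x_1+ix_2$ by a lattice, and the Hamiltonian is
$$
H=\frac{p_1^2+p_2^2}{2\lambda(x)}+V(x),\qquad \lambda>0 .
$$
The functions $\lambda$ and $V$ and the coefficients of integrals are real and $C^\infty$ on $\mathbb T$. An integral polynomial in the momenta is *trivial* if it is a polynomial in $H$. We call the system *separable* if, after a rotation of the coordinates,
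$$
\lambda=\alpha_1(x_1)+\alpha_2(x_2),\qquad \lambda V=\beta_1(x_1)+\beta_2(x_2), \tag{1}
$$
where $\alpha_j,\beta_j$ are functions on $\mathbb T$. A separable system has the quadratic integral
$$
Q=p_1^2-2(\alpha_1H-\beta_1)=-p_2^2+2(\alpha_2H-\beta_2).
$$

**Theorem 1.** *Let $V$ be nonconstant, and suppose that the system has a nontrivial polynomial integral. Then the system is separable, and every polynomial integral that is even in the momenta is a polynomial in $H$ and $Q$.*

*If there is an integral of odd degree, then $\lambda$ and $V$ depend on only one of the coordinates in (1), say $x_1$, and every polynomial integral is a polynomial in $H$ and $p_2$.*

The published results in this direction concern flat metrics. For these, degrees 3 and 4 were treated by Bialy [2], Denisova and Kozlov [3], Denisova, Kozlov, and Treschev [4], and Agapov and Aleksandrov [5]. Mironov [6] treated degree 5 for analytic potentials. In arbitrary degree, Kozlov and Treshchev [7] settled the case of trigonometric polynomials, and potentials with special Fourier spectra were studied in [4, 8]. Theorem 1 does not cover constant $V$, that is, the conjecture on geodesic flows from [9].

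It suffices to assume integrability on finitely many energy levels.

**Theorem 2.** *Let $V$ be nonconstant, and suppose that the system is not separable. Then for each $d\ge1$ there are at most $d(d+1)$ values $E>\max V$ for which the flow on the level $H=E$ has a nonconstant integral of degree at most $d$ in the momenta.*

This is a classical counterpart of the theorem of Feldman, Knörrer, and Trubowitz [10] on two-dimensional Schrödinger operators that are finite-gap at all energies. For magnetic geodesic flows, a statement involving several energy levels was obtained by Agapov and Valyuzhenich [11].

Our strategy resembles Mironov's proof [12] that Nakayashiki operators in two variables cannot have smooth real doubly periodic coefficients. There, reality gives an antiholomorphic involution of the spectral data. The involution controls the branch points and forces the real family to pass through a degenerate member.

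Our counterparts of the spectral data are the complex conics $H(x,\cdot)=E$, which an integral presents as branched coverings of the line. The degenerate member is the conic with $E=V(x)$. Double periodicity allows a branch point to move only if the corresponding momentum is real or purely imaginary. Passing through the degenerate conic then leaves room for only two directions of such momenta, and they are orthogonal.

Bialy and Mironov [13] showed that these branch points are Riemann invariants of the equations for an integral of a geodesic flow. For degrees 3 and 4 they proved, by the maximum principle, that the complex invariants are constant [14]. Lemma 1 below extends that idea to every degree and to conformal factors that change sign.

Section 2 is devoted to the ramification points and yields separation of variables where $dV\ne0$. Section 3 extends the separation to the whole torus and contains the proofs of Theorems 1 and 2.

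## 2. Ramification Points of an Integral

We first write down the equations for an integral on the complex energy levels. Lemma 1 locates the moving ramification points at real energies. Lemmas 2 and 3 show that they fill real lines in the momentum plane, and Lemma 4 shows that they are simple. In Lemma 5 we deduce local separation of variables.

By reversibility, the even and odd parts of an integral are integrals. Up to the end of Lemma 10, $V$ is nonconstant and $F$ is a nontrivial *even* integral. Put
$$
p=p_1-ip_2,\qquad q=p_1+ip_2,\qquad \mu=\mu_E=2\lambda(E-V).
$$
The point $x$ is always real, while the momenta may be complex. The level $H=E$ is given by $pq=\mu$. The antiholomorphic involution $(p,q)\mapsto(\bar q,\bar p)$ conjugates the values of $H$ and $F$.

Replacing $pq$ by $2\lambda(H-V)$, we write $F$ uniquely as
$$
F=a_0(x,H)+\sum_{k=2,4,\dots,n}\bigl(a_k(x,H)p^k+\bar a_k(x,H)q^k\bigr),\qquad a_n\not\equiv0 . \tag{2}
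$$
Here the $a_k(x,E)$ are polynomials in $E$, the bar conjugates their coefficients, and $a_0$ is real.

On the level $H=E$, the Hamiltonian field multiplied by $\lambda$ equals
$$
X_1+X_2=q\partial_z+p\partial_{\bar z}+\mu_z\partial_p+\mu_{\bar z}\partial_q,\qquad
X_j=p_j\partial_j+\tfrac12(\partial_j\mu)\partial_{p_j},
$$
where $\partial_j=\partial/\partial x_j$. Each $X_j$ is tangent to the level. The function (2) is an integral if and only if
$$
\partial_{\bar z}a_k+\mu\,\partial_za_{k+2}+(k+2)\mu_za_{k+2}=0,\qquad k=0,2,\dots,n, \tag{3}
$$
with $a_{n+2}=0$. As in the argument of Birkhoff and Kolokoltsov [15], $a_n$ is holomorphic on $\mathbb T$, so $a_n=C(E)$ is independent of $x$. Since $F$ is nontrivial, $n\ge2$.

Let $f(x,p)=f_E(x,p)$ be the restriction of $F$ to the level, with $q=\mu/p$. It is a Laurent polynomial in $p$ whose coefficients are polynomials in $E$, and
$$
pf_{\bar z}+qf_z+\mu_zf_p=0. \tag{4}
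$$

Put $J=(p\partial_p-q\partial_q)F$, so that $J=pf_p$. The zeros of $J$ are the *ramification points*. We call such a point *fixed* if $dH\wedge dF=0$ there, and *moving* otherwise. When $p\ne0$, a ramification point is fixed exactly if $d_xf=0$.

**Lemma 1.** *Let $E$ be real and $C(E)\ne0$. Then $|p|=|q|$ at every moving point of energy $E$.*

*Proof.* In view of the involution, it is enough to show that there are no moving points in
$$
\mathcal O=\{|p|>|q|\}=\{(x,p):|p|^2>|\mu(x)|\}.
$$
If $pq=\mu$ and $|p|=|q|$, then $q=\pm\bar p$. At such points $F$ is real, since it is even. Moreover, $f\sim Cp^n$ as $p\to\infty$, uniformly in $x$. Hence the preimage in $\mathcal O$ of a compact subset of $\mathbb C\setminus\mathbb R$ is compact.

At a ramification point in $\mathcal O$, equation (4) gives
$$
|f_z|^2-|f_{\bar z}|^2=\bigl(1-|q/p|^2\bigr)|f_z|^2\ge0, \tag{5}
$$
with equality only if the point is fixed.

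Put $f^\varepsilon=f-\varepsilon p$, where $\varepsilon\in\mathbb C$ is a small regular value of $f_p$. The set $\Sigma_\varepsilon=\{f_p=\varepsilon\}\subset\mathcal O$ is a smooth oriented surface. Since $f_p$ is holomorphic in $p$, the projection $\Sigma_\varepsilon\to\mathbb T$ preserves orientation wherever it is a local diffeomorphism. On $\Sigma_\varepsilon$ we have $df^\varepsilon=d_xf$, and $f^\varepsilon$ is bounded there uniformly in $\varepsilon$.

Let $\chi\ge0$ be a smooth function with compact support in the upper half-plane, and let $\omega$ be $\chi$ times the area form. Let $\omega'$ be a horizontal translate of $\omega$ whose support misses all the sets $f^\varepsilon(\Sigma_\varepsilon)$. Then $\omega-\omega'=d\eta$, where $\eta$ has compact support in the upper half-plane.

Let $W\subset\mathcal O$ be the preimage under $f$ of a relatively compact neighborhood of $\operatorname{supp}\eta$ in this half-plane. For small $\varepsilon$, the restriction of $(f^\varepsilon)^*\eta$ to $W$ has compact support. The Stokes formula and the area formula give
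$$
0=\int_{\Sigma_\varepsilon\cap W}(f^\varepsilon)^*\omega
=\int_{\mathbb T}\ \sum_{(x,p)\in\Sigma_\varepsilon\cap W}\chi(f^\varepsilon)\bigl(|f_z|^2-|f_{\bar z}|^2\bigr)\,dx_1dx_2 .
$$
The sum has at most $2n$ terms, and they are bounded. Letting $\varepsilon\to0$, we obtain the same identity for the zeros of $f_p$, counted with multiplicity. The new integrand is continuous in $x$, and its terms are nonnegative by (5). So every term vanishes. The lower half-plane is treated in the same way. Thus every ramification point in $\mathcal O$ with a nonreal value of $f$ is fixed.

Suppose now that $\mathcal O$ contains a moving point. All nearby ramification points are moving, so $f$ is real at them. Over an open dense set of $x$, these zeros of $f_p$ have locally constant multiplicities and are smooth functions $p(x)$. For such a zero, $r(x)=f(x,p(x))$ is real and $dr=d_xf$. Hence $|f_z|=|f_{\bar z}|$, and the point is fixed by (5). This contradiction proves the lemma.

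**Lemma 2.** *Fix $x$. Suppose that along a branch of the curve $J(x,p,q)=0$ either $p$ or $q$ tends to infinity, while $H$ has a finite complex limit. Then the branch consists of fixed points.*

*Proof.* By the involution we may assume that $p\to\infty$. We construct formal series
$$
\hat p=\zeta+\sum_{j=1,3,\dots}u_j\zeta^{-j},\qquad \hat q=\sum_{j=1,3,\dots}v_j\zeta^{-j}
$$
with $\hat p\hat q=\mu$ and $\hat p_{\bar z}=\hat q_z$. To this end, put $v_1=\mu$ and $v_{j+2}=-\sum_{k+l=j+1}u_kv_l$, and let $u_j$ be the solution of $\partial_{\bar z}u_j=\partial_zv_j$ on $\mathbb T$ with zero mean. All coefficients are polynomials in $E$.

We have $\hat p\hat p_{\bar z}+\hat q\hat p_z=\mu_z$. By (4), the series $g=f(x,\hat p)$ therefore satisfies $\hat pg_{\bar z}+\hat qg_z=0$. The highest coefficient of $g$ that depends on $x$ would be holomorphic on $\mathbb T$, hence constant. So $g$ is independent of $x$, and $d_xf=-f_p\,d_x\hat p$ at $p=\hat p$.

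Expressing $\zeta$ through $p$, we get $f_z=Af_p$ and $f_{\bar z}=Bf_p$, where $A,B\in\mathbb C[E][[p^{-1}]]$ for our fixed $x$. In a local parameter of the branch, $E$ is holomorphic and $p$ has a pole. We may thus substitute the branch into these identities. As $f_p=0$ on it, we obtain $d_xf=0$, which proves the lemma.

Call $E$ *admissible* if $E>\max V$ and $C(E)\ne0$.

**Lemma 3.** *At a moving point of admissible energy the momentum is real, and $J(x,\cdot)$ vanishes on the whole line that it spans.*

*Proof.* Since $\mu>0$, the equality $|p|=|q|$ of Lemma 1 means that $q=\bar p$.

Let $Y$ be the compact Riemann surface of an irreducible component of the curve $J(x,\cdot)=0$ through the point. The function $H$ is nonconstant on $Y$, because $J$ does not vanish identically on a conic of admissible energy. All but finitely many points of $Y$ are moving.

Consider the meromorphic function $\rho=p/q$ on $Y$. We apply Lemma 1 at all real energies with $C(E)\ne0$, including those near and below $V(x)$. It shows that $|\rho|=1$ on $H^{-1}(\mathbb R\cup\{\infty\})$ outside a finite set. This preimage has no isolated points, so $|\rho|=1$ on all of it.

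At any other point of $Y$, the value of $H$ is finite and nonreal. There $p$ and $q$ are finite by Lemma 2, and $pq=2\lambda(H-V)\ne0$. Thus $\rho$ has no poles and is constant, so the component is a line through the origin. This proves the lemma.

On an admissible level we also use the angle $\varphi$ defined by $p=\sqrt\mu\,e^{-i\varphi}$, $q=\sqrt\mu\,e^{i\varphi}$. Then $\mathcal O=\{\operatorname{Im}\varphi>0\}$, and the function $f(x,\varphi)$ satisfies
$$
\cos\varphi\,\partial_1f+\sin\varphi\,\partial_2f+\frac{\cos\varphi\,\partial_2\mu-\sin\varphi\,\partial_1\mu}{2\mu}\,f_\varphi=0. \tag{6}
$$
In particular, at a ramification point $d_xf$ annihilates the vector $(\cos\varphi,\sin\varphi)$.

**Lemma 4.** *At a moving point of admissible energy, $f_{\varphi\varphi}\ne0$.*

*Proof.* Suppose that $f_\varphi(x_0,\cdot)$ has a zero of order $k\ge2$ at a moving point $\varphi_0$. Put $e=(\cos\varphi_0,\sin\varphi_0)$ and $e'=(-\sin\varphi_0,\cos\varphi_0)$. Differentiating (6) in $\varphi$, we get $d_xf_\varphi(e)=-d_xf(e')\ne0$. Hence
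$$
|s|^{-1}f_\varphi\bigl(x_0+se,\ \varphi_0+|s|^{1/k}t\bigr)\to\pm A+Bt^k\qquad(s\to\pm0)
$$
locally uniformly in $t\in\mathbb C$, with real $A,B\neq0$. For at least one sign the limit has a nonreal zero. So there are nonreal ramification points arbitrarily close to $(x_0,\varphi_0)$. They are moving by continuity, contrary to Lemma 1. This proves the lemma.

For an angle $\theta$ modulo $\pi/2$, form the fields $X_1,X_2$ in the coordinates rotated through $\theta$. Let $A_\theta$ be the closed set of points $x$ over which $X_1f=X_2f=0$ on all energy levels. This condition is polynomial in $E$, so it suffices to check it for infinitely many $E$.

Let $e_1,e_2$ be the rotated frame and $e^1,e^2$ its dual. On an admissible level put $\tau=2\mu\,d_xf/f_\varphi$, where $d_x$ is taken at constant $\varphi$. Then the condition $X_1f=X_2f=0$ reads
$$
\tau=(e_1\mu)\tan(\varphi-\theta)\,e^1-(e_2\mu)\cot(\varphi-\theta)\,e^2. \tag{7}
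$$

**Lemma 5.** *Every point $x$ of the set $U=\{dV\ne0\}$ belongs to $A_\theta$ for exactly one $\theta=\theta(x)$ modulo $\pi/2$. The function $\theta(x)$ is locally constant on $U$.*

*Proof.* We first show that every open subset of $U$ contains a smaller one with the following property: the lines through the origin on which $J(x,\cdot)$ vanishes are among two orthogonal lines, with continuous angles $\theta(x)$ and $\theta(x)+\pi/2$.

Write $P=(p_1,p_2)$, and let $F=F_0+F_2+\cdots$ be the homogeneous decomposition. Each homogeneous component of $J$ vanishes on the lines in question. Where $F_2$ is not a multiple of $p_1^2+p_2^2$, the quadratic component of $J$ is proportional to a nonzero real traceless form, and the property holds.

Suppose that $F_2$ is a multiple of $p_1^2+p_2^2$ on an open set. The linear part of the equation $\{H,F\}=0$ shows that $dF_0$ is proportional to $dV$. So locally $F_0=h(V)$, and $G=F-h(H)$ is a smooth integral near $P=0$ that vanishes at $P=0$. Let $G_k$ be the first term of its Taylor series in $P$ that is not identically zero. It exists because $(p\partial_p-q\partial_q)G=J$.

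The part of degree $k-1$ of $\{H,G\}=0$ is $\nabla V\cdot\partial_PG_k=0$. Hence $G_k=b(x)(P\wedge\nabla V)^k$. Where $b\ne0$, the component of degree $k$ of $J$ is a nonzero multiple of $(P\wedge\nabla V)^{k-1}(P\cdot\nabla V)$. The property holds in this case too.

Next we prove (7) on such an open set, for a given admissible $E$. By continuity we may work near a point where the zeros $\varphi_j(x)$ of $f_\varphi$ have constant multiplicities $k_j$, and each of them is either always fixed or always moving. Such points are dense.

Near a fixed zero, $f$ is a constant plus a multiple of $(\varphi-\varphi_j(x))^{k_j+1}$, so $\tau$ has no pole there. By Lemmas 3 and 4, the moving zeros are simple and are congruent to $\theta$ modulo $\pi/2$. The form $\tau$ is rational in $e^{2i\varphi}$. By (2), it tends to $\pm i\,d\mu$ as $\operatorname{Im}\varphi\to\pm\infty$. Therefore
$$
\tau=\xi_1\tan(\varphi-\theta)-\xi_2\cot(\varphi-\theta),\qquad \xi_1+\xi_2=d\mu .
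$$
Taking residues in (6), we find $\xi_1(e_2)=\xi_2(e_1)=0$. This is (7).

The set of pairs $(x,\theta)$ with $x\in A_\theta$ is compact. Hence every $x\in U$ lies in some $A_\theta$.

For $x\in U$, choose an admissible $E$ with $d\mu(x)\ne0$. Expand (7) in powers of $e^{2i\varphi}$ as $\operatorname{Im}\varphi\to+\infty$. The coefficient of $e^{2i\varphi}dz$ equals $-2ie^{-4i\theta}\mu_{\bar z}$. The coefficients of $\tau$ are smooth in $x$, since the leading coefficient of $f_\varphi$ does not vanish. So $\theta(x)$ is unique modulo $\pi/2$ and smooth.

It remains to prove that $d\theta=0$. Put $\tau'=\tau/2\mu$. Applying $d_x$ to $d_xf=f_\varphi\tau'$, we get
$$
d_x\tau'+\tau'_\varphi\wedge\tau'=0.
$$
By (7), the second term has only simple poles. The double poles of the first term must then vanish, that is,
$$
(e_1\mu)(e_2\theta)=(e_2\mu)(e_1\theta)=0 .
$$
These relations are affine in $E$, so they hold for all $E$. Taking $E=V(x)$ at the point $x$, we obtain
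$$
(e_1V)(e_2\theta)=(e_2V)(e_1\theta)=0. \tag{8}
$$
In particular, $d\theta\wedge dV=0$ on $U$.

If $d\theta\not\equiv0$, then by Sard's theorem $d\theta\ne0$ at some point of a regular level of $V$. Near the level circle through this point we have $\theta=\theta(V)$ with $\theta'\ne0$. By (8), one of $e_1V$, $e_2V$ vanishes throughout a connected neighborhood of the circle. So the nearby level circles are closed straight lines whose direction varies with $V$. This is impossible, since nonparallel closed lines on a torus intersect. This proves the lemma.

## 3. Separation of Variables on the Whole Torus

A smooth potential may be constant on open sets, and Lemma 5 gives no information there. We cross these sets along complex level surfaces of $f$, which are described in Lemmas 6 and 7. Lemma 8 produces a quadratic integral in a region of separation, and Lemma 9 continues it along the level surfaces. Lemma 10 shows that the region is the whole torus. The theorems are proved after that.

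In Lemmas 6 and 7 the energy is fixed and admissible.

**Lemma 6.** *There is a finite set $N$ such that for $c\notin\mathbb R\cup N$ the set $\{f=c\}\cap\mathcal O$ consists of $n$ disjoint smooth graphs $p=p(x)$ over $\mathbb T$. For each graph the complex form $\sigma=p_1dx_1+p_2dx_2$ is closed.*

*Proof.* By Lemma 1, the ramification points in $\mathcal O$ are critical points of both $\operatorname{Re}f$ and $\operatorname{Im}f$. By Sard's theorem, their values form a totally disconnected set. So the value does not change when a zero of $f_p$ in $\mathcal O$ is followed continuously along a short segment in $\mathbb T$.

For nonreal $c$, the set of $x$ over which $c$ is a ramification value is therefore open. It is also closed, since $\{f=c\}\cap\mathcal O$ is compact. Hence the nonreal ramification values form a finite set $N$ independent of $x$.

The sets $\{f=c\}\cap\mathcal O$ thus form a continuous family of unramified coverings of $\mathbb T$ over each half-plane with $N$ removed. For large $c$ the covering consists of $n$ graphs $p\sim(c/C)^{1/n}$. So it is trivial for all $c$.

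On a graph, (4) gives $pp_{\bar z}+qp_z=\mu_z=(pq)_z$, whence $p_{\bar z}=q_z$. This says that $\sigma=(p\,dz+q\,d\bar z)/2$ is closed, and proves the lemma.

We call these graphs *sections* and identify them with the forms $\sigma$.

Call a real number $c$ *regular* if it is a critical value neither of $f$ on the real energy level nor of $\operatorname{Re}f$ on $\mathcal O$. Almost every $c$ is regular. For regular $c$, remove the ramification points from the compact set $\{f=c,\ \operatorname{Im}\varphi\ge0\}$, and call the components of the remainder *sheets*. A sheet projects to $\mathbb T$ by a local diffeomorphism. Since a simple real root stays real, a sheet is either real or contained in $\mathcal O$.

For a point $y$ of a sheet and small real $\varepsilon\ne0$, let $y_\varepsilon$ be the nearby solution of $f=c+i\varepsilon$ over the same point of $\mathbb T$. We use only those signs of $\varepsilon$ for which $y_\varepsilon\in\mathcal O$. These are both signs for a sheet in $\mathcal O$, and the sign of $f_\varphi$ for a real sheet. Denote by $\sigma_\varepsilon$ the section through $y_\varepsilon$.

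**Lemma 7.** *Let $y$ lie on a sheet $S$.*

(a) *For every $y'\in S$ and all sufficiently small $\varepsilon$, the point $y'_\varepsilon$ lies on $\sigma_\varepsilon$.*

(b) *If the projection of $S$ is not all of $\mathbb T$, then its closure contains a closed curve $\gamma$ such that $\oint_\gamma\sigma_\varepsilon\to I$ as $\varepsilon\to0$. The limit $I$ is real, nonzero, and independent of the sign of $\varepsilon$. In particular, $\gamma$ is not homologous to zero.*

*Proof.* For (a), join $y$ to $y'$ by a path in $S$ and apply the implicit function theorem along it.

For (b), note that the removed ramification points are real and moving, because $c$ is regular. By Lemma 4, near each of them
$$
f-c=\pm\bigl(t^2-s(x)\bigr),\qquad ds\ne0 .
$$
Here $t(x,\varphi)$ is holomorphic in $\varphi$ and real for real $\varphi$, and $t_\varphi>0$. So the removed points form finitely many circles, given locally by $t=s=0$. Three collars adjoin each circle: a real one with $f_\varphi>0$, a real one with $f_\varphi<0$, and one in $\mathcal O$.

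The sheet $S$ is not compact, since otherwise it would cover $\mathbb T$. Hence it contains a collar of one of these circles $\Gamma$. The projection $\gamma$ of $\Gamma$ is an immersed curve tangent to $\ker d_xf$. By (6), it is tangent to the nonzero vector $(p_1,p_2)$. Consequently,
$$
I=\oint_\Gamma(p_1dx_1+p_2dx_2)
$$
is real and nonzero.

The equation $t^2=s\pm i\varepsilon$ has exactly one root with $\operatorname{Im}t>0$, and this root is continuous in $s$. Over $\gamma$ these roots form a closed curve, which tends to $\Gamma$ as $\varepsilon\to0$. By (a), applied to a point of the collar, this curve lies on $\sigma_\varepsilon$. This proves the lemma.

By Lemma 5, some $A_\theta$ contains a component of $U$. Rotate the coordinates so that $\theta=0$. Let $\Omega$ be the connected component of the interior of $A_0$ that contains this component of $U$.

By the same lemma, a point of $U\cap\overline\Omega$ has a neighborhood in $A_0$, and so belongs to $\Omega$. Hence
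$$
dV=0\quad\text{on }\partial\Omega . \tag{9}
$$
Since $V$ is nonconstant on $\Omega$, the function $\mu_E$ is constant on $\Omega$ for at most one $E$. From now on we exclude this value from the admissible ones.

**Lemma 8.** *For admissible $E$ we have $\partial_1\partial_2\mu=0$ on $\Omega$. Moreover, there are a real polynomial $\Phi$ and a real smooth function $m$ on all of $\mathbb T$ such that over $\Omega$*
$$
dm=\partial_1\mu\,dx_1,\qquad f=\Phi(R),\qquad R=p_1^2-m .
$$

*Proof.* Over $\Omega$, the function $f$ is annihilated by $[X_1,X_2]=\frac12(\partial_1\partial_2\mu)\partial_\varphi$. This gives the first assertion.

On the universal covering of $\Omega$, choose a real $m$ with $dm=\partial_1\mu\,dx_1$. Then $X_1R=X_2R=0$, and
$$
R=\tfrac14(p^2+q^2)+\tfrac12\mu-m.
$$
For large $p$, the even function $f$ is a Laurent series $\Phi$ in $R$. The equations $X_jf=0$ say that $\Phi$ does not depend on $x$.

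Take a point of $\Omega$ with $\partial_j\mu\ne0$ for some $j$. The reflection $p_j\mapsto-p_j$ reverses $X_j$. So the difference between $f$ and its reflection is annihilated by $X_j$. It vanishes on the surface $p_j=0$, which is transverse to $X_j$ over our point. Hence it vanishes near that surface and, being analytic in $\varphi$, on the whole conic over our point.

At this point $f$ is thus even in both $p_1$ and $p_2$, and so it is a real polynomial in $p_1^2$. Therefore $\Phi$ is a real polynomial of degree $n/2$.

Add a constant to $m$ so that $\Phi$ has no term of degree $n/2-1$. Comparing the coefficients of $p^{n-2}$, we find
$$
m=\frac\mu2-\operatorname{Re}\frac{a_{n-2}}{2nC}.
$$
The right-hand side is a smooth function on $\mathbb T$. This proves the lemma.

**Lemma 9.** (a) *If a smooth simple closed curve in $\Omega$ bounds a disk in $\mathbb T$, then this disk lies in $\Omega$.*

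(b) *If $\Omega$ contains a closed straight line parallel to a coordinate axis, then $\Omega=\mathbb T$.*

*Proof.* Let $D$ be the open disk in case (a), and let $D=\mathbb T$ in case (b). In case (b) we may assume that the line, denoted by $\gamma_0$, is parallel to the $x_2$-axis.

It suffices to prove that $f(x,\cdot)$ is even in $p_1$ for all $x\in D$ and all admissible $E$. Indeed, $X_1f$ and $X_2f$ then have opposite parities in $p_1$ and zero sum. So both vanish, $D\subset A_0$, and hence $D\subset\Omega$.

On a section with $f=c$ we have $\Phi(R)=c$ over the connected set $\Omega$. So $R$ has a constant value $R(\sigma)$ there. Fix $x\in D$. For $(x,p)\in\mathcal O$ with $f(x,p)\notin\mathbb R\cup N$, put
$$
R_x(p)=R(\sigma),\quad\text{where $\sigma$ is the section through }(x,p).
$$
The function $R_x$ is holomorphic, $\Phi(R_x)=f(x,\cdot)$, and $R_x\sim p^2/4$ at infinity.

We claim that $R_x$ extends holomorphically to $|p|^2>\mu(x)$, with real boundary values. The set where $f(x,\cdot)$ is real is a finite union of analytic arcs. Near all but finitely many of its points, $R_x$ coincides, on each side where it is defined, with a holomorphic branch of $\Phi^{-1}\circ f$. The exceptional points are removable, since $R_x$ is locally bounded. Regular values are dense, so it is enough to verify the following for each point $y$ of a sheet $S$ over $x$:

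*the limit of $R(\sigma_\varepsilon)$ is independent of the sign of $\varepsilon$, and it is real if $S$ is real.*

If $S$ has a point $y'$ over $\Omega$, then by Lemma 7(a) the limit equals $R(y')$, and the assertion holds.

Suppose that the projection of $S$ misses $\Omega$. Then so does the curve $\gamma$ of Lemma 7(b). In case (a) this curve lies in the disk, which is impossible. In case (b) it misses $\gamma_0$, and so it is homologous to $l\gamma_0$ with an integer $l\ne0$. Since $\sigma_\varepsilon$ is closed,
$$
\oint_{\gamma_0}p_2\,dx_2\to I/l,\qquad\text{where}\quad p_2^2=\mu-m-R(\sigma_\varepsilon).
$$
The number $R(\sigma_\varepsilon)$ is nonreal, because $\Phi$ is real. So $\operatorname{Re}p_2$ and $\operatorname{Im}p_2$ have constant signs along $\gamma_0$. As $I$ is real, any limit value $R_*$ of $R(\sigma_\varepsilon)$ is real and satisfies
$$
R_*\le\min_{\gamma_0}(\mu-m),\qquad \int_{\gamma_0}\sqrt{\mu-m-R_*}\;|dx_2|=|I/l| .
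$$
The integral is strictly monotone in $R_*$, so these conditions determine $R_*$. The claim follows.

By Schwarz reflection, $R_x$ is a Laurent polynomial that is real on the circle $|p|^2=\mu(x)$. It is even, since $\Phi^{-1}\circ f$ has only one branch asymptotic to $p^2/4$. Hence
$$
R_x=\tfrac14(p^2+q^2)+\mathrm{const}=p_1^2+\mathrm{const},
$$
and $f(x,\cdot)=\Phi(R_x)$ is even in $p_1$. This proves the lemma.

**Lemma 10.** $\Omega=\mathbb T$.

*Proof.* Suppose not. Every loop in $\Omega$ lies in a compact connected subsurface of $\Omega$. By Lemma 9(a), we can add to this subsurface the disks bounded by its contractible boundary circles without leaving $\Omega$. The result is a disk or a noncontractible annulus. So $\pi_1(\Omega)$ embeds in $\pi_1(\mathbb T)$. Being free, it is trivial or cyclic. Thus $\Omega$ is an open disk or a noncontractible open annulus.

Write $\partial\Omega=B_0\cup B_1$, where $B_0,B_1$ are the limit sets of the two ends of the annulus. For a disk put $B_0=B_1=\partial\Omega$. These sets are connected. By (9) and Sard's theorem, $V$ has a constant value $E_j$ on $B_j$. Then $\mu_{E_j}$ vanishes on $B_j$ together with its differential.

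The function $\mu_E$ is affine in $E$. Taking an affine combination of the functions $m$ of Lemma 8 for two admissible energies, we obtain smooth functions $u_0,u_1$ on $\mathbb T$ with
$$
du_j=\partial_1\mu_{E_j}\,dx_1\quad\text{on }\overline\Omega .
$$
By Sard's theorem again, $u_j$ is constant on $B_j$. Normalize this constant to zero and put $v_j=\mu_{E_j}-u_j$. Then $u_j=v_j=0$ on $B_j$. In $\Omega$, the functions $u_j$ are constant on vertical segments, and the functions $v_j$ are constant on horizontal segments.

By Lemma 9(b), $\Omega$ contains no closed vertical or horizontal line. So a vertical or horizontal ray from a point of $\Omega$ either reaches $\partial\Omega$ or is dense in $\mathbb T$. In both cases continuity gives
$$
u_0u_1=v_0v_1=0\quad\text{on }\Omega . \tag{10}
$$

Let $E_0=E_1$. Then $u_0-u_1$ and $v_0-v_1$ are constant on $\Omega$. By (10), each of $u_0,v_0$ takes at most two values there, and so is constant. Hence $\mu_{E_0}$ is constant on $\Omega$, and it vanishes on the boundary. Thus $V=E_0$ on $\Omega$, although $\Omega$ meets $U$.

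Let $E_0\ne E_1$. Then $\Omega$ is an annulus. Let $\delta$ be its core curve. One of the axes, say the horizontal one, is not parallel to the homology class of $\delta$. Take a lift $\tilde\delta$ to the plane and the lift $\tilde\Omega$ containing it. The set $\tilde\Omega$ lies between the two neighboring lifts of $\delta$.

A horizontal line therefore meets $\tilde\Omega$ in bounded intervals, finitely many of which meet $\tilde\delta$. The line passes from one side of $\tilde\delta$ to the other, so one of these intervals has its endpoints on different sides. Its projection is a horizontal segment in $\Omega$ joining $B_0$ to $B_1$.

On this segment $v_0=v_1=0$. By (10), on it we have
$$
4\lambda^2(E_0-V)(E_1-V)=u_0u_1=0 .
$$
But $V$ varies continuously from $E_0$ to $E_1$ along the segment. This contradiction proves the lemma.

*Proof of Theorem 1.* If $G\neq0$ is an integral that is odd in the momenta, then $G^2$ is a nontrivial even integral. Indeed, $G^2=h(H)$ would give $h(V)=0$ at zero momentum, and so $h=0$. Thus the system has a nontrivial even integral $F$.

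By Lemmas 8 and 10, in suitably rotated coordinates $\partial_1\partial_2\mu_E=0$ on $\mathbb T$ for infinitely many $E$. So the Fourier spectra of $\lambda$ and $\lambda V$ lie on the coordinate axes, which gives (1). These two functions are not both constant, so the axes do not depend on the choice of $F$.

By the same lemmas, $F$ is a polynomial in $p_1^2$ and $p_2^2$. Hence $F=\sum c_{kl}(x)H^kQ^l$, and
$$
\sum(p_1\partial_1c_{kl}+p_2\partial_2c_{kl})H^kQ^l=0 .
$$
Separate the parts even and odd in $p_1$. Since $H$ and $Q$ are algebraically independent on each fiber, all the $c_{kl}$ are constant.

Suppose that there is an integral of odd degree, and let $G$ be its odd part. Then $G^2=\Psi(H,Q)$ with a polynomial $\Psi\ne0$. For each $x$, the polynomial $G(x,\cdot)$ is therefore odd in $p_1$ or odd in $p_2$, and it vanishes on the corresponding line $p_j=0$. This means that $\Psi(H,Q)$ is divisible by
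$$
Q+2(\alpha_1(x_1)H-\beta_1(x_1))\quad\text{or by}\quad Q-2(\alpha_2(x_2)H-\beta_2(x_2)).
$$
The polynomial $\Psi$ has finitely many linear factors. If both pairs $(\alpha_j,\beta_j)$ were nonconstant, we could choose $x_1$ and $x_2$ so that neither divisibility holds. So one pair is constant, say the second, and $p_2$ is an integral.

The even integrals are now polynomials in $H$ and $p_2^2$. For an odd integral $G$, the product $p_2G$ is such a polynomial and vanishes at $p_2=0$. Hence $G$ is a polynomial in $H$ and $p_2$. This completes the proof of Theorem 1.

*Proof of Theorem 2.* Suppose that a level $E>\max V$ carries a nonconstant integral of degree at most $d$. Its even part, or else the square of its odd part, is a nonconstant even integral on this level. It has the form (2) with $n\le2d$, and its coefficients satisfy (3) for this value of $E$. We may assume that $a_0$ has zero mean.

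We describe all such solutions for arbitrary real $E$. Let $\langle\,\cdot\,\rangle$ denote the mean over $\mathbb T$. Given $c=(c_2,c_4,\dots,c_{2d})\in\mathbb C^d$, put $c_0=0$ and $a_{2d}=c_{2d}$. For $k=2d-2,\dots,2,0$, define $a_k$ successively by
$$
b_k=\mu\,\partial_za_{k+2}+(k+2)\mu_za_{k+2},\qquad
\partial_{\bar z}a_k=\langle b_k\rangle-b_k,\qquad \langle a_k\rangle=c_k .
$$
The nonzero solutions of (3) with $n\le 2d$ and with real $a_0$ of zero mean correspond exactly to the vectors $c\ne0$ such that
$$
\langle b_k\rangle=0\ \text{ for all }k,\qquad \operatorname{Im}a_0(x)=0\ \text{ for all }x. \tag{11}
$$

This is a real linear system in $2d$ unknowns. The coefficients of $\operatorname{Re}c_{2j}$ and $\operatorname{Im}c_{2j}$ in it are polynomials in $E$ of degree at most $j$. So each minor of order $2d$ has degree at most $2(1+\dots+d)=d(d+1)$.

If (11) has a nonzero solution for more than $d(d+1)$ values of $E$, then all these minors vanish identically. In that case (11) has a nonzero solution $c(E)$ that is polynomial in $E$. Substituting the corresponding $a_k$ into (2), we obtain a nontrivial polynomial integral on the whole phase space. By Theorem 1 the system is separable, contrary to the hypothesis. This completes the proof of Theorem 2.
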